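\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lra}{\longrightarrow}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sym}{\textnormal{Sym}}
\newcommand{\pr}{\textnormal{pr}}

\begin{document}

\title{Syzygies of subvarieties of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

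\begin{abstract}
We prove Mukai's conjecture for smooth subvarieties $X$ of a complex abelian variety and polarizations $A$ induced from the ambient variety. The bound is optimal and independent of the dimension: $K_X+(p+3)A+B$ satisfies Property $(N_p)$ for every nef divisor $B$.
\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Green \cite{G1}, if $A$ is an ample divisor on a smooth curve $C$ then $K_C+mA$ satisfies Property $(N_p)$ for $m\ge p+3$. Mukai's conjecture predicts the same for
\[ K_X+(n+2+p)A+B \]
on a smooth projective variety $X$ of dimension $n$, where $A$ is ample and $B$ is nef. Ein and Lazarsfeld \cite{EL} proved this when $A$ is very ample, and Bangere and Lacini \cite{BL} treat the case in which $A$ is base-point-free and $B=0$. For $A$ merely ample, Caucci and Park \cite{CP} have recently found counterexamples in every dimension $n\ge2$. This leaves the problem of deciding for which polarizations the prediction survives.

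On abelian varieties much more is true than Mukai asks. Confirming a conjecture of Lazarsfeld, Pareschi \cite{P2} showed that Green's bound $m\ge p+3$ holds there in every dimension. Our aim here is to prove that the same bound holds on all their smooth subvarieties.

We begin with some notation. Given an ample line bundle $L$ on a smooth complex projective variety $X$, put
\[ S=\Sym\, H^0(X,L), \qquad R=R(X,L)=\bigoplus_{h\ge0}H^0(X,L^{h}), \]
and write $K_{p,q}(X;L)=\textnormal{Tor}^S_p(R,\CC)_{p+q}$. One says that $L$ satisfies $(N_p)$ if $K_{i,q}(X;L)=0$ whenever $i\le p$ and $q\ge2$. Thus $(N_0)$ means that $L$ defines a projectively normal embedding, $(N_1)$ adds that the ideal of $X$ is generated by quadrics, and so on. The ring $R$ is \emph{Koszul} if $\CC$ has a linear free resolution over $R$.

Throughout the paper $Y$ is a complex abelian variety of dimension $g$, and $A$ is an ample line bundle on $Y$. We consider a smooth connected projective variety $X$ of dimension $n\ge1$, with an \emph{unramified} morphism
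\[ a:X\lra Y. \]
The main example is the inclusion of a smooth subvariety. In general such a morphism exists exactly when $\Omega_X$ is globally generated, in which case one can use the Albanese map.

We prove:

\begin{theoremalpha}\label{ThmA}
Let $B$ be a nef line bundle on $X$, and put $L=K_X+m\,a^*A+B$.
\begin{enumerate}
\item[(i).] If $m\ge p+3$, then $L$ satisfies $(N_p)$.
\item[(ii).] If $m\ge4$, then $R(X,L)$ is Koszul.
\end{enumerate}
\end{theoremalpha}

\noindent For $X=Y$ and $B=0$ these are the theorems of Pareschi \cite{P2} and Kempf \cite{K}, and both bounds are already sharp for elliptic curves. For an arbitrary smooth subvariety, the best earlier bounds for $(N_p)$ that we know of come from applying \cite{EL} to $3A$ or \cite{BL} to $2A$. They require $m\ge3(n+1+p)$, or else $B=0$ and $m$ even with $m\ge 2(n+1+p)$.

The polarization $a^*A$ cannot be replaced by an arbitrary ample divisor on $X$. Indeed, the surface of \cite{CP} is the product of a curve of genus two and an elliptic curve, so it lies in an abelian threefold. Yet it carries an ample divisor $H$ for which $K_X+5H$ fails $(N_0)$.

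Theorem \ref{ThmA} follows from a finer statement involving the \emph{basepoint-freeness threshold} $\beta(A)$ of Jiang and Pareschi, whose definition is recalled in \S1. By \cite[\S8]{JP} one always has $\beta(A)\le1$, with strict inequality exactly when $A$ is base-point-free.

\begin{theoremalpha}\label{ThmB}
Let $P$ be a line bundle on $X$, and let $m>0$ be a real number such that $P-m\,a^*A$ is nef. Put $L=K_X+P$.
\begin{enumerate}
\item[(i).] If $q\ge2$ and
\[ m\ >\ \frac{p+q}{q-1}\cdot\beta(A), \]
then $K_{p,q}(X;L)=0$. In particular, $L$ satisfies $(N_p)$ if $m>(p+2)\beta(A)$.
\item[(ii).] If $m\ge4\beta(A)$, then $R(X,L)$ is Koszul.
\end{enumerate}
\end{theoremalpha}

\noindent When $X=Y$, statement (i) is due to Caucci \cite{C}.

In two situations one obtains conclusions for all ample divisors on $X$.

\begin{corollaryalpha}\label{CorC}
Let $H$ be any ample line bundle on $X$.
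\begin{enumerate}
\item[(i).] Suppose that $X\subseteq Y$, that $Y$ has Picard number one, and that $2n\ge g+3$. Then $K_X+(p+3)H+B$ satisfies $(N_p)$ for every nef $B$.
\item[(ii).] For each $p$ there is a connected finite \'etale covering $\pi:X'\to X$ such that $\pi^*(K_X+H)$ satisfies $(N_p)$.
\end{enumerate}
\end{corollaryalpha}

The proofs use Green's method \cite{G2} of converting syzygies into the cohomology of ideals of diagonals on products of $X$. It may help to describe the argument first for $p=0$, assuming that $a$ is an embedding. The essential point is then to show that
\[ H^1\big(X\times X,\ I_\Delta\otimes(L\boxtimes L)\big)=0. \tag{*} \]
Consider the difference map
\[ \delta:X\times X\lra Y, \qquad \delta(x,x')=a(x)-a(x'). \]
When $X=Y$ this map is flat, and $I_\Delta$ is the pull-back of the ideal $I_0$ of the origin. This is the starting point of \cite{LPP}. For a proper subvariety $\delta$ is not flat, so we work with the derived pull-back $\LL\delta^*I_0$. The Fourier--Mukai transform shows that this complex satisfies the analogue of (*), with no loss depending on $n$ or $g$.

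The complex $\LL\delta^*I_0$ differs from $I_\Delta$ by shifted exterior powers of the conormal bundle of $X$, placed along the diagonal. These can be resolved by the symmetric powers $\Sym^s\Omega_X$. Now the restriction of $L\boxtimes L$ to the diagonal contains \emph{two} copies of $K_X$, one more than Kodaira vanishing needs. The spare copy is the determinant twist that Griffiths' vanishing theorem requires for $\Sym^s\Omega_X$. So the error terms use up none of the positivity of $A$. For higher syzygies several diagonals appear at once, but they are indexed by the edges of a tree, and each edge that is collapsed frees one more copy of $K_X$.

The resulting vanishing theorem is established in \S1. Section 2 contains the applications to syzygies.

\section{A vanishing theorem on products}

In this section we prove a Kodaira-type theorem for the diagonals indexed by a tree.

First we recall some definitions from \cite{JP}. A coherent sheaf $\FF$ on $Y$ is IT(0) if
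\[ H^i(Y,\FF\otimes\alpha)=0 \ \text{ for all } i>0 \text{ and all } \alpha\in\textnormal{Pic}^0(Y). \]
Let $\mu_b:Y\to Y$ denote multiplication by $b$. For a positive rational number $x=c/b$, one says that $\FF\langle xA\rangle$ is IT(0) if $\mu_b^*\FF\otimes A^{cb}$ is. This does not depend on how $x$ is written as a fraction. Then
\[ \beta(A)=\inf\big\{\,x\in\mathbf{Q}_{>0}\ \big|\ I_0\langle xA\rangle \text{ is IT(0)}\,\big\}. \]
For the skyscraper sheaf $\CC_0$ at the origin, $\CC_0\langle xA\rangle$ is IT(0) for every $x$.

Let $T$ be a finite tree, and denote by $X^T$ the product of copies of $X$ indexed by its vertices. Order the two endpoints of each edge $e$ in any way. This determines a projection $\pr_e:X^T\to X\times X$, and we set
\[ \delta_e=\delta\circ\pr_e:X^T\lra Y, \qquad I_T=\bigotimes_e{}^{\LL}\ \pr_e^*I_\Delta. \]
We regard $I_T$ as an object of the bounded derived category of coherent sheaves on $X^T$, and $H^i$ of a complex means hypercohomology. Line bundles are written additively or multiplicatively as convenient.

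\begin{theorem}\label{Tree}
Let $P$ be a line bundle on $X^T$ such that the real divisor class
\[ P-\beta(A)\cdot\sum_e\delta_e^*A \]
is ample. Then $H^i\big(X^T,\ \omega_{X^T}\otimes P\otimes I_T\big)=0$ for $i>0$.
\end{theorem}

The proof rests on two lemmas. The first combines Kodaira vanishing with the Fourier--Mukai transforms of ample bundles, a device that goes back to Hacon \cite{Hac}.

\begin{lemma}\label{FM}
Let $Z$ be a smooth projective variety with morphisms $\phi_1,\dots,\phi_k:Z\to Y$, and let $x>0$ be rational. Suppose that $\FF_1,\dots,\FF_k$ are coherent sheaves on $Y$ such that each $\FF_j\langle xA\rangle$ is \textnormal{IT(0)}. If $P$ is a line bundle on $Z$ such that $P-x\sum_j\phi_j^*A$ is ample, then
\[ H^i\Big(Z,\ \omega_Z\otimes P\otimes\bigotimes_j{}^{\LL}\ \LL\phi_j^*\FF_j\Big)=0 \ \text{ for } i>0. \]
\end{lemma}

\begin{proof}
If $\pi:Z'\to Z$ is a finite \'etale covering, then $\omega_{Z'}=\pi^*\omega_Z$ and $\OO_Z$ is a summand of $\pi_*\OO_{Z'}$. So vanishings of this kind can be checked after pulling back to $Z'$.

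Write $x=c/b$, and choose such a covering on which $\phi_j\circ\pi=\mu_b\circ\phi_j'$ for some morphisms $\phi'_j:Z'\to Y$. Then
\[ \pi^*\LL\phi_j^*\FF_j=\LL\phi_j'^*\big(\mu_b^*\FF_j\otimes A^{cb}\big)\otimes\phi_j'^*A^{-cb}, \]
and $cb\cdot\phi_j'^*A$ is numerically equivalent to $x\cdot\pi^*\phi_j^*A$. We may therefore assume that the $\FF_j$ are themselves IT(0), and that $P$ is ample.

Call a vector bundle on $Y$ \emph{special} if its pull-back under some isogeny is a direct sum of ample line bundles. We claim that every IT(0) sheaf $\FF$ has a possibly infinite resolution
\begin{equation}\label{Res} \cdots\lra W_1\lra W_0\lra\FF\lra0 \end{equation}
by special bundles. We use two results of Mukai \cite[Theorem 2.2, Proposition 3.11]{M}:
\begin{itemize}
\item The Fourier--Mukai transform $\Phi:D^b(Y)\to D^b(\widehat Y)$ is an equivalence. Its inverse $\Psi$ is the transform in the other direction, followed by $(-1)^*[g]$. In particular $\Psi$ carries a sheaf to a complex with cohomology in degrees $\le0$.
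\item If $H$ is ample on $\widehat Y$, then $\Psi(H^{-1})$ is a special vector bundle, placed in degree $0$.
\end{itemize}
As $\FF$ is IT(0), we have $\FF=\Psi(G_0)$ for a sheaf $G_0$. Choose an exact sequence
\[ 0\lra G_1\lra (H^{-1})^{\oplus r}\lra G_0\lra0 \]
with $H$ ample, and apply $\Psi$. This gives a triangle $\Psi(G_1)\to W_0\to\FF$ with $W_0$ special. Since $\Psi(G_1)$ has no cohomology in degree $1$, the map $W_0\to\FF$ is surjective and $\Psi(G_1)$ is its kernel. Repeating the construction with $G_1$, and so on, produces \eqref{Res}.

It follows that $\bigotimes^{\LL}\LL\phi_j^*\FF_j$ is represented by a complex in degrees $\le0$ whose terms are finite direct sums of bundles
\[ W=\phi_1^*W^{(1)}\otimes\cdots\otimes\phi_k^*W^{(k)}, \]
with each $W^{(j)}$ special. On a suitable finite \'etale covering of $Z$, such a bundle becomes a direct sum of nef line bundles. Hence $H^i(Z,\omega_Z\otimes P\otimes W)=0$ for $i>0$ by Kodaira vanishing. Terms in degree $<-\dim Z$ do not affect hypercohomology in positive degrees, so the Lemma follows from the hypercohomology spectral sequence.
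\end{proof}

Say that a complex is \emph{built from} a collection of complexes if it can be obtained from them in finitely many steps by forming extensions, direct summands, and shifts $[j]$ with $j\ge0$. Each of these operations preserves the vanishing of $H^i$ for all $i>0$, and each is compatible with exact functors.

\begin{lemma}\label{Build}
On $X\times X$, the ideal sheaf $I_\Delta$ is built from
\[ \LL\delta^*I_0, \qquad \LL\delta^*\CC_0, \qquad\text{and}\qquad \Delta_*\Sym^s\Omega_X \quad (s\ge0). \]
\end{lemma}

\begin{proof}
The scheme-theoretic fibre $\delta^{-1}(0)$ is $X\times_YX$. Because $a$ is unramified, the diagonal is an open and closed subscheme of it, say $\delta^{-1}(0)=\Delta\sqcup D$. The complex $\KK=\LL\delta^*\CC_0$ is supported on this fibre, so it splits as
\[ \KK=\KK_\Delta\oplus\KK_D, \quad\text{with } \mathcal{H}^0(\KK_\Delta)=\OO_\Delta. \]
The composition $\OO_{X\times X}\to\KK\to\OO_\Delta$ is the restriction map. The octahedral axiom applied to it gives a distinguished triangle
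\[ \LL\delta^*I_0\lra I_\Delta\lra\KK_D\oplus\tau_{\le-1}\KK_\Delta\lra \LL\delta^*I_0[1]. \]
Here $\KK_D$ is a summand of $\LL\delta^*\CC_0$. So it remains to deal with $\tau_{\le-1}\KK_\Delta$, which is an iterated extension of the complexes $\mathcal{H}^{-i}(\KK_\Delta)[i]$ for $i\ge1$.

Let $V=I_0/I_0^2$. Since $I_0$ generates $I_\Delta$ near the diagonal, there is an exact sequence of vector bundles
\begin{equation}\label{Conormal} 0\lra N^*\lra V\otimes\OO_X\lra I_\Delta/I_\Delta^2=\Omega_X\lra0 \end{equation}
on $X$, which defines $N^*$. We assert that
\[ \mathcal{H}^{-i}(\KK_\Delta)=\Delta_*\Lambda^iN^*. \]
In fact, choose local parameters $y_1,\dots,y_g$ at $0\in Y$. In a neighborhood of $\Delta$, the complex $\KK$ is the Koszul complex of the functions $\delta^*y_j$. Reducing $1$-cycles modulo $I_\Delta$ defines a map $\mathcal{H}^{-1}\to \Delta_*N^*$, and exterior multiplication defines maps $\Lambda^i\mathcal{H}^{-1}\to\mathcal{H}^{-i}$. These are isomorphisms. To check this locally, change the $g$ generators of $I_\Delta$ by an invertible matrix so that $n$ of them form a regular sequence and the others are zero.

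Finally, \eqref{Conormal} gives rise to the exact sequence
\[ 0\to\Lambda^iN^*\to\Lambda^iV\otimes\OO_X\to\Lambda^{i-1}V\otimes\Omega_X\to\cdots\to\Sym^i\Omega_X\to0. \]
Thus $\Lambda^iN^*[i]$ is an iterated extension of the complexes $\Lambda^{i-s}V\otimes\Sym^s\Omega_X[i-s]$ for $0\le s\le i$. All of these shifts are non-negative, as required.
\end{proof}

We can now give the:

\begin{proof}[Proof of Theorem \ref{Tree}]
Ampleness is an open condition, so there is a rational number $x>0$ such that $I_0\langle xA\rangle$ is IT(0) and $P-x\sum_e\delta_e^*A$ is ample. Apply Lemma \ref{Build} to one factor of $I_T$ at a time. This reduces us to showing that
\begin{equation}\label{Reduced} H^i\Big(X^T,\ \omega_{X^T}\otimes P\otimes\bigotimes_e{}^{\LL}\ \pr_e^*\GG_e\Big)=0 \ \text{ for } i>0 \end{equation}
in the following situation. There is a set $C$ of edges such that
\[ \GG_e=\Delta_*\Sym^{s_e}\Omega_X \ \text{ for } e\in C, \qquad \GG_e=\LL\delta^*\FF_e \ \text{ for } e\notin C, \]
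where each $\FF_e$ is either $I_0$ or $\CC_0$.

Let $U$ be the tree obtained from $T$ by contracting the edges in $C$, and let $j:X^U\hookrightarrow X^T$ be the corresponding partial diagonal. For $e\in C$, denote by $u(e)$ the vertex of $U$ to which $e$ is contracted. The preimage of a vertex of $U$ is a subtree of $T$, and so has one more vertex than it has edges. Therefore
\[ j^*\omega_{X^T}=\omega_{X^U}\otimes\bigotimes_{e\in C}\pr_{u(e)}^*\omega_X. \]
Contracting an edge of a tree never identifies the endpoints of another edge, so the remaining edge projections stay flat. We may thus apply flat base change and the projection formula to the edges of $C$ in turn. This identifies the group in \eqref{Reduced} with $H^i$ of the complex
\begin{equation}\label{Contracted} \omega_{X^U}\otimes j^*P\otimes\bigotimes_{e\in C}\pr_{u(e)}^*\big(\Sym^{s_e}\Omega_X\otimes\omega_X\big)\otimes\bigotimes_{e\notin C}{}^{\LL}\ \LL(\delta_e\circ j)^*\FF_e \end{equation}
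on $X^U$.

We handle the symmetric powers as in the usual proof of Griffiths' vanishing theorem. Let $\pi:Z\to X^U$ be the fibre product, over $e\in C$, of the bundles $\PP(\pr_{u(e)}^*\Omega_X)$ of one-dimensional quotients. Denote by $\xi_e$ their tautological classes, and put
\[ \xi=\sum_{e\in C}(s_e+n)\,\xi_e. \]
Since $\Omega_X$ has rank $n$ and determinant $\omega_X$,
\[ \RR\pi_*\big(\omega_Z\otimes\OO_Z(\xi)\big)=\omega_{X^U}\otimes\bigotimes_{e\in C}\pr_{u(e)}^*\big(\Sym^{s_e}\Omega_X\otimes\omega_X\big). \]
Set $P'=\xi+\pi^*j^*P$ and $\phi_e=\delta_e\circ j\circ\pi$. Then \eqref{Contracted} has the same cohomology as the complex
\[ \omega_Z\otimes P'\otimes\bigotimes_{e\notin C}{}^{\LL}\ \LL\phi_e^*\FF_e \]
on $Z$. Moreover
\[ P'-x\sum_{e\notin C}\phi_e^*A\ =\ \xi+\pi^*j^*\Big(P-x\sum_{e\notin C}\delta_e^*A\Big). \]
The class in parentheses is ample, because the omitted terms $\delta_e^*A$ are nef. The class $\xi$ is $\pi$-ample, and it is nef because $\Omega_X$ is globally generated. Hence the right-hand side is ample, and Lemma \ref{FM} gives \eqref{Reduced}.
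\end{proof}

\section{Proof of Theorems \ref{ThmA} and \ref{ThmB}}

We keep the hypotheses of Theorem \ref{ThmB}. Thus $L=K_X+P$, where $P-m\,a^*A$ is nef and $m>0$, and we abbreviate $\beta=\beta(A)$. The canonical bundle $K_X$ is nef because $\Omega_X$ is globally generated, and $a^*A$ is ample because $a$ is finite. In particular $L$ is ample.

For powers of $L$, the hypothesis of Theorem \ref{Tree} becomes a matter of linear algebra.

\begin{proposition}\label{Form}
Attach an integer $h_v\ge1$ to each vertex $v$ of $T$, and assume that the real quadratic form
\[ Q(z)=m\sum_vh_vz_v^2\ -\ \beta\sum_{e=\{v,w\}}(z_v-z_w)^2 \]
is positive definite. Then $H^i\big(X^T,\ I_T\otimes\boxtimes_vL^{h_v}\big)=0$ for $i>0$.
\end{proposition}

\begin{proof}
Let $\mathsf{H}$ be the positive definite Hermitian form representing $c_1(A)$, and let $d_e:Y^T\to Y$ be the difference map attached to $e$. The class
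\[ A_Q=m\sum_vh_v\,\pr_v^*A-\beta\sum_ed_e^*A \]
on $Y^T$ is represented by the Hermitian form $Q\otimes\mathsf{H}$, so it is ample. Its pull-back to $X^T$ is then ample as well.

Now $\boxtimes_vL^{h_v}=\omega_{X^T}\otimes P_T$, where
\[ P_T=\sum_v\pr_v^*\big((h_v-1)K_X+h_vP\big). \]
The class $P_T-\beta\sum_e\delta_e^*A$ is the sum of the pull-back of $A_Q$ and a nef class. So Theorem \ref{Tree} applies.
\end{proof}

Given a globally generated vector bundle $E$ on $X$, write $M_E$ for the kernel of $H^0(E)\otimes\OO_X\to E$. The next lemma is the standard link between diagonals and these kernel bundles. For stars it underlies Green's criterion, as in \cite{LPP} and \cite[\S1]{ELY}.

\begin{lemma}\label{Leaf}
Let $E$ be a vector bundle on $X$.
\begin{enumerate}
\item[(i).] If $H^1\big(X\times X,\,I_\Delta\otimes(E\boxtimes L^h)\big)=0$, then the multiplication map
\[ H^0(E)\otimes H^0(L^h)\lra H^0(E\otimes L^h) \]
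is surjective. If this holds for all $h\gg0$, then $E$ is globally generated.
\item[(ii).] Attach a vector bundle $E_u$ to each vertex $u$ of $T$. Let $w$ be a leaf with neighbor $v$, and suppose that $E_w$ is globally generated and has no higher cohomology. Then the groups $H^i\big(X^T,\,I_T\otimes\boxtimes_uE_u\big)$ are unchanged if one deletes $w$ and replaces $E_v$ by $E_v\otimes M_{E_w}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map in (i) is restriction of sections to the diagonal. For $h\gg0$ the bundle $E\otimes L^h$ is globally generated, so surjectivity of this map forces $H^0(E)\otimes\OO_X\to E$ to be surjective.

For (ii), twist $0\to I_\Delta\to\OO_{X\times X}\to\OO_\Delta\to0$ by $\pr_2^*E_w$ and push forward. The hypotheses give
\[ \RR\pr_{1*}\big(I_\Delta\otimes\pr_2^*E_w\big)=M_{E_w}. \]
The assertion follows by applying flat base change and the projection formula to the map that forgets the coordinate $w$.
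\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
(i). Let $T$ be the star with center $0$ and leaves $1,\dots,k$. Place $L^h$ at the center and $L$ at each leaf. By the Cauchy--Schwarz inequality,
\[ (z_0-z_j)^2\ \le\ \frac{h+k}{h}\Big(\frac hk\,z_0^2+z_j^2\Big). \]
Summing over $j$, we see that Proposition \ref{Form} applies provided that
\begin{equation}\label{Star} m\ >\ \frac{h+k}{h}\,\beta. \end{equation}

Our hypothesis implies that $m>\beta$, so \eqref{Star} holds for $k=1$ and all $h\gg0$. Hence $L$ is globally generated by Lemma \ref{Leaf}(i), and it has no higher cohomology by Kodaira vanishing. We may therefore remove all the leaves using Lemma \ref{Leaf}(ii), and find that
\[ H^1\big(X,\ M_L^{\otimes k}\otimes L^h\big)=0 \]
whenever \eqref{Star} holds. By hypothesis this is so for $k=p+1$ and $h=q-1$.

On the other hand, $K_{p,q}(X;L)$ is the cokernel of the map on global sections determined by the surjection in
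\[ 0\to\Lambda^{p+1}M_L\otimes L^{q-1}\to\Lambda^{p+1}H^0(L)\otimes L^{q-1}\to\Lambda^pM_L\otimes L^q\to0 \]
(see \cite[\S1]{EL}). So it injects into $H^1(X,\Lambda^{p+1}M_L\otimes L^{q-1})$. This group vanishes, since $\Lambda^{p+1}M_L$ is a summand of $M_L^{\otimes p+1}$. The last assertion of (i) follows because $\frac{i+q}{q-1}\le p+2$ for all $i\le p$ and $q\ge2$.

(ii). Here we use paths, as in \cite{IM}, together with the iterated kernel bundles of \cite{P1}. Let $T$ be the path with vertices $0,1,\dots,k$, where $k\ge1$. Place $L^h$ at the vertex $k$, with $h\ge1$, and $L$ at the others. Since $\beta\le m/4$,
\begin{align*}
Q(z)\ &\ge\ \frac m4\Big(4\sum_{j=0}^kz_j^2-\sum_{j=1}^k(z_{j-1}-z_j)^2\Big)\\
&=\ \frac m4\Big(2z_0^2+2z_k^2+\sum_{j=1}^k(z_{j-1}+z_j)^2\Big).
\end{align*}
The last form is positive definite, so Proposition \ref{Form} applies for all $k$ and $h$.

Put $E_0=L$ and $E_j=M_{E_{j-1}}\otimes L$. We show by induction that each $E_j$ is globally generated and has no higher cohomology, and that
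\begin{equation}\label{Mult} H^0(E_j)\otimes H^0(L^h)\lra H^0(E_j\otimes L^h) \end{equation}
is surjective for all $h\ge1$. Assume this for all indices less than $j$, so that $E_j$ is defined. Removing the vertices $0,\dots,j-1$ in turn from the path with $k=j$ and $h=1$ shows that $E_j$ has no higher cohomology. (For $j=0$ this is Kodaira vanishing.) Removing the same vertices from the path with $k=j+1$ gives
\[ H^1\big(X\times X,\ I_\Delta\otimes(E_j\boxtimes L^h)\big)=0 \ \text{ for all } h\ge1, \]
and Lemma \ref{Leaf}(i) completes the induction.

Now consider the graded $R$-modules $\Gamma_j=\bigoplus_{h\ge0}H^0(E_j\otimes L^h)$. The surjectivity of \eqref{Mult} yields exact sequences
\[ 0\lra\Gamma_{j+1}(-1)\lra H^0(E_j)\otimes_\CC R\lra\Gamma_j\lra0, \]
while $\Gamma_0(-1)$ is the irrelevant ideal of $R$. Splicing these sequences together produces a linear free resolution of $\CC$.
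\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Apply Theorem \ref{ThmB} with $P=m\,a^*A+B$, and recall that $\beta(A)\le1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
(i). Having Picard number one, $Y$ is simple. By a theorem of Hartshorne \cite{Har}, every smooth proper subvariety of a simple abelian variety has ample normal bundle. By Sommese's Lefschetz theorem \cite{S}, this implies that $\pi_i(Y,X)=0$ for $i\le2n-g$. As $2n-g\ge3$, the restriction map
\[ H^2(Y,\mathbf{Z})\lra H^2(X,\mathbf{Z}) \]
is an isomorphism of Hodge structures. Hence $H$ is numerically equivalent to the restriction of a line bundle on $Y$. That bundle is ample, since $Y$ has Picard number one and $H$ is ample. Taking it as $A$, we apply Theorem \ref{ThmB} with $P=(p+3)H+B$ and $m=p+3$.

(ii). Choose $\varepsilon>0$ such that $H-\varepsilon\,a^*A$ is nef, and an integer $b$ with $\varepsilon b^2>p+2$. Let $\pi:X'\to X$ be a connected component of the pull-back of $\mu_b:Y\to Y$. The induced map $a':X'\to Y$ is unramified, and $\pi^*H-\varepsilon b^2\,a'^*A$ is nef. Since $K_{X'}=\pi^*K_X$, Theorem \ref{ThmB} applies on $X'$.
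\end{proof}

\begin{remark}
The hypothesis that $a$ is unramified enters in two ways. It separates the diagonal from the rest of $X\times_YX$ in Lemma \ref{Build}, and it makes $\Omega_X$ globally generated. We do not know whether Theorem \ref{ThmA} remains true when $a$ is only assumed to be finite.
\end{remark}

\begin{remark}
For abelian varieties themselves, Caucci's proof \cite{C} works in every characteristic. Our argument depends on Kodaira vanishing in Lemma \ref{FM}, and it would be interesting to know what happens for their subvarieties in positive characteristic.
\end{remark}

\end{document}
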